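# Superconformal symmetry of the supersymmetric $M_\ell$ chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $M_\ell$ models are chains of interacting fermions, equivalent to spin $\ell/2$ XXZ chains with a dynamic lattice supersymmetry. Their scaling limits are conjectured to be the $\mathcal N=2$ superconformal minimal models. For closed chains and every $\ell$, the Fourier modes of the lattice density, supercurrent and energy density are shown to converge at low energy to the generators of two commuting $\mathcal N=2$ superconformal algebras. The low-energy states form minimal-model representations of level at most $\ell$. If the number of sites is $\pm1$ modulo $\ell+2$, the ground state generates a representation with the predicted central charge $3\ell/(\ell+2)$, and the low-energy correlation functions of these modes converge to those of the $\ell$-th minimal model. No assumption on Bethe roots is made.

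## 1 Introduction

Critical lattice models are expected to acquire the symmetry of a conformal field theory (CFT) at large distances. For the $M_\ell$ models [1, 2], one generator of the expected symmetry is already exact on the lattice. These models describe fermions on a chain, of which at most $\ell$ may be consecutive. The simplest one is
$$Q=\sum_{x=1}^N(1-n_{x-1})\,c_x\,(1-n_{x+1}),\qquad H=\{Q,Q^\dagger\},$$
acting on configurations without neighbouring particles. In terms of its cluster sizes, the $M_\ell$ model is a spin $\ell/2$ chain whose supercharge changes the number of spins [3, 4]. Fendley, Nienhuis and Schoutens [2] conjectured that its scaling limit is the $\ell$-th member of the $\mathcal N=2$ minimal series, which has the central charges
$$c_k=\frac{3k}{k+2},\qquad k=0,1,2,\dots$$

The conjecture is supported by index computations and the Bethe ansatz [1, 2], by numerical studies [5, 6], and by the ground-state overlaps of Hagendorf and Liénardy [7], whose asymptotics for $\ell=1$ agree with CFT. The closest rigorous results concern spin $1/2$. Kozlowski [8] obtained the conformal finite-size energies of a family of XXZ Bethe states. Duminil-Copin, Kozlowski, Lammers and Manolescu [9] proved that the six-vertex height function converges to the Gaussian free field, in a range that includes the anisotropy of the $M_1$ model. The lattice Virasoro generators of Koo and Saleur [10] are known to converge for free fermions [11]. To our knowledge, a superconformal algebra has not been derived from an interacting chain.

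In this article, we derive it for the closed $M_\ell$ chains and all $\ell$. We show that the low-energy states carry two commuting $\mathcal N=2$ algebras, whose generators are limits of explicit lattice operators. Only the central charges $c_k$ with $k\leqslant\ell$ can occur. For $N\equiv\pm1$ modulo $\ell+2$, we identify the representation generated by the ground state and find $k=\ell$. If $\ell$ is odd and $N$ is coprime to $\ell+2$, then $k=\ell$ on the whole low-energy space. We do not determine the multiplicities of the representations, and we do not exclude $k<\ell$ in the remaining cases.

The proof combines three observations. First, two transfer matrices with very different rapidities hardly scatter off each other, as in the light-cone picture of [12]. This forces the density to obey a wave equation. Second, the lattice supercurrent is the commutator of the density with the supercharge, so that the wave equation generates the entire algebra. Third, the functional relations familiar from [13] give one-sided bounds by subharmonicity, wherever the zeros of the eigenvalues lie. At a large imaginary twist they bound the central charge from above. The charge of the ground state bounds it from below.

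The article is organised as follows. In Section 2 we define the models and state the main theorem. In Section 3 we analyse the transfer matrices at low energy. We construct the superconformal algebra in Section 4 and determine its central charge in Section 5. Section 6 contains our conclusions.

## 2 The models and their low-energy limit

We fix $\ell\geqslant1$ and write $p=\ell+2$, $\gamma=\pi/p$ and $\{m\}=\sin(m\gamma)/\sin\gamma$. Constants $C$ never depend on $N$.

**Supercharge and Hamiltonian.** On $V=\mathbb C^{\ell+1}$, with basis $|0\rangle,\dots,|\ell\rangle$, the local supercharge and the Hamiltonian density of [4, 7] are
$$\mathfrak q|m\rangle=\sum_{k=0}^{m-1}a_{m,k}|k,m-k-1\rangle,\qquad a_{m,k}=\sqrt{\frac{\{m+1\}}{\{m-k\}\{k+1\}}},$$
$$h=\mathfrak q\mathfrak q^\dagger-(1\otimes\mathfrak q^\dagger)(\mathfrak q\otimes1)-(\mathfrak q^\dagger\otimes1)(1\otimes\mathfrak q)+\tfrac12(\mathfrak q^\dagger\mathfrak q\otimes1+1\otimes\mathfrak q^\dagger\mathfrak q).\tag{2.1}$$

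We describe a configuration of the closed chain by its set $X\subset\mathbb Z_N$ of empty sites, or *holes*. It must meet every arc of $\ell+1$ sites. The Hilbert space $\mathcal F_N$ is spanned by the corresponding exterior products $e_{x_1}\wedge\dots\wedge e_{x_L}$. If $x$ is the $(k+1)$-th site of a cluster of $m$ particles, the operator $d_x$ acts as $a_{m,k}\,e_x\wedge$. If $x$ is a hole, it acts as zero. We set $Q=\sum_xd_x$ and $H=\{Q,Q^\dagger\}$.

Order the holes as $x_1<\dots<x_L<x_{L+1}=x_1+N$ and let $m_i=x_{i+1}-x_i-1$. The sector with $L$ holes is then the subspace of $\mathbb C^{\mathbb Z_N}\otimes V^{\otimes L}$, with coordinates $(x_1;m_1,\dots,m_L)$, on which $\sum_i(m_i+1)=N$ and the relabelling $x_i\to x_{i+1}$ acts as $(-1)^{L-1}$. In these coordinates $H=\sum_ih_{i-1,i}$, where $h_{i-1,i}$ moves the hole $x_i$.

**Zero-energy states.** After a diagonal change of basis, $Q$ is the coboundary operator of the full simplex on $\mathbb Z_N$, relative to the subcomplex generated by the arcs of $N-\ell-1$ sites. For $np<N<(n+1)p$, this subcomplex has the homotopy type of $S^{2n-1}$ [14, Theorem 3.5]. For such $N$, there is therefore a unique zero-energy state $\psi_N$, and it has $L=2n+1$ holes (see also [15]). We normalise it to one.

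**Lattice modes.** With $v=\frac12p^2\sin\gamma$, we define
$$\mathsf H=\frac{N}{2\pi v}H,\qquad\mathsf C=L-\frac{2N}p,\qquad\rho_m=\sum_{x\in X}e^{2\pi imx/N},\qquad\mathsf Q_m=\sqrt{\frac N{2\pi v}}\sum_xe^{2\pi imx/N}d_x.$$
We call $\mathsf C$ the charge. The modes of the energy density are $\mathsf T_m=\frac12(\{\mathsf Q_m,\mathsf Q_0^\dagger\}+\{\mathsf Q_0,\mathsf Q_{-m}^\dagger\})$. We have the exact relations
$$[\rho_m,\rho_n]=0,\qquad[\rho_n,\mathsf Q_m]=\mathsf Q_{m+n},\qquad\mathsf Q_0^2=0,\qquad\{\mathsf Q_0,\mathsf Q_0^\dagger\}=\mathsf H.\tag{2.2}$$

**Low-energy limit.** Let $\Pi_\Lambda$ project onto $\mathsf H\leqslant\Lambda$, $|\mathsf C|\leqslant\Lambda$. We have no a priori bound on its rank, and therefore take limits along a free ultrafilter on the integers $N\equiv r\pmod p$, where $r$ is fixed. Bounded sequences $\phi_N\in\mathcal F_N$, modulo null sequences, form a Hilbert space with scalar product $\lim\langle\phi_N|\phi'_N\rangle$. Let $\mathcal D$ be the subspace represented by sequences with $\phi_N=\Pi_\Lambda\phi_N$ for some $\Lambda$, and let $\mathcal H$ be its closure. A lattice operator $A$ has the limit $\hat A:\mathcal D\to\mathcal D$ if $\langle\phi|\hat A|\phi'\rangle=\lim\langle\phi_N|A|\phi_N'\rangle$ for all such sequences.

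**The $\mathcal N=2$ algebra.** The Ramond algebra has integer modes and the relations
$$\begin{gathered}[J_m,J_n]=\tfrac c3m\,\delta_{m+n,0},\quad[J_m,G_n^\pm]=\pm G^\pm_{m+n},\quad[L_m,J_n]=-nJ_{m+n},\\ [L_m,G_n^\pm]=(\tfrac m2-n)G^\pm_{m+n},\quad[L_m,L_n]=(m-n)L_{m+n}+\tfrac c{12}(m^3-m)\delta_{m+n,0},\\ \{G_m^\pm,G_n^\pm\}=0,\quad\{G_m^+,G_n^-\}=L_{m+n}+\tfrac{m-n}2J_{m+n}+\tfrac c6(m^2-\tfrac14)\delta_{m+n,0}.\end{gathered}\tag{2.3}$$
A representation is unitary if $J_m^\dagger=J_{-m}$, $L_m^\dagger=L_{-m}$ and $(G_m^+)^\dagger=G^-_{-m}$. We use the following classification [16, 17]. An irreducible unitary highest-weight module with $c<3$ has $c=c_k$ for some $k\geqslant0$. For each $k$ there are finitely many such modules, and on them the eigenvalues of $J_0-\frac12$ lie in $\frac1{k+2}\mathbb Z$. We call them the *modules of level $k$*.

**Theorem 2.1.** *For every $\ell$, $r$ and ultrafilter, the following holds.*

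*(i) The space $\mathcal D$ carries two supercommuting unitary representations of (2.3), with a common central operator $c$, such that*
$$\hat\rho_m=J_m+\bar J_{-m}\ \ (m\neq0),\qquad\hat{\mathsf C}=J_0+\bar J_0,$$
$$\hat{\mathsf Q}_m=G^+_m+\bar G^+_{-m},\qquad\hat{\mathsf T}_m=L_m+\bar L_{-m}-\tfrac c{12}\delta_{m,0}.$$

*(ii) $\mathcal H$ is an orthogonal sum of tensor products of two modules of equal level $k$. Each level that occurs satisfies $k\leqslant\ell$ and $p\mid2r(k+2)$. In particular, only $k=\ell$ occurs if $\ell$ is odd and $r$ is coprime to $p$.*

*(iii) If $r=\pm1$, then the ground state generates the product of two modules with $c=3\ell/(\ell+2)$ and highest weights $L_0=\bar L_0=c/24$, $J_0=\bar J_0=\pm c/6$.*

The data in (iii) do not depend on the ultrafilter. The theorem therefore yields ordinary limits.

**Corollary 2.2.** *Let $A_1,\dots,A_n$ be among the operators $\rho_m$ $(m\neq0)$, $\mathsf Q_m$, $\mathsf Q_m^\dagger$, $\mathsf T_m$, and let $\Lambda$ be large enough. As $N\to\infty$ with $N\equiv1$, or with $N\equiv-1\pmod p$, the correlation function*
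$$\langle\psi_N|A_1\Pi_\Lambda A_2\cdots\Pi_\Lambda A_n|\psi_N\rangle$$
*converges to the corresponding correlation function of the $\ell$-th minimal model. For any $r$, every accumulation point of eigenvalues of $\mathsf H$ with bounded charge is an eigenvalue of $L_0+\bar L_0-c/12$ on one of the products in (ii).*

## 3 Transfer matrices

In this section, we relate $H$ to a family of transfer matrices and determine the form of their eigenvalues at low energy.

### 3.1 The $R$-matrices

For $1\leqslant j\leqslant\ell+1$, let $W_j=\mathbb C^{j+1}$ with
$$S^z|m\rangle=(m-\tfrac j2)|m\rangle,\qquad S^+|m\rangle=\sqrt{\{m+1\}\{j-m\}}\,|m+1\rangle,\qquad S^-=(S^+)^\dagger.$$
Thus $V=W_\ell$. The Lax operator on $W_1\otimes V$ is
$$\mathcal L(\lambda)=\frac1{\cosh\lambda}\begin{pmatrix}\sinh(\lambda+i\gamma S^z)&i\sin\gamma\,S^-\\ i\sin\gamma\,S^+&\sinh(\lambda-i\gamma S^z)\end{pmatrix}.$$
Because $p\gamma=\pi$, its quantum determinant equals one. Let $R_j(u)$, acting on $W_j\otimes V$, be the fusion of $j$ Lax operators whose arguments are spaced by $i\gamma$ and centred at $\lambda=u/p$. We use the following standard properties [18, 19].

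- The matrices conserve the total spin and obey the Yang–Baxter equation. The $R$-matrix of $V\otimes V$ at rapidity difference $\nu$ is $R_\ell(\nu+i\pi/2)$.
- $R_j$ is holomorphic for $|\mathrm{Im}\,u|<\pi$, and $[R_j(u),S^z\otimes1]=O(e^{-|\mathrm{Re}\,u|/p})$.
- $R_{\ell+1}(0)=0$ and $R_\ell(i\pi/2)=i^\ell P$, where $P$ is the permutation.

On the lowest vector, the product of the Lax weights telescopes:
$$R_j(u)|0,0\rangle=i^j\,\frac{\cosh(\lambda-i\gamma(j+1)/2)}{\cosh(\lambda+i\gamma(j-1)/2)}\,|0,0\rangle.\tag{3.1}$$
Let $\check R(\nu)=i^{-j}PR_j(\nu+i\pi/2)$, $\mu=\nu/p$ and $\mathsf k=e^{i\gamma S^z}$. Sending the parameter of a spin-$1/2$ line to $\pm\infty$ in the Yang–Baxter equation gives
$$(e^{\pm\mu}\mathsf k^{\pm1}\otimes S^++S^+\otimes\mathsf k^{\mp1})\,\check R=\check R\,(\mathsf k^{\pm1}\otimes S^++e^{\pm\mu}S^+\otimes\mathsf k^{\mp1}).\tag{3.2}$$
For real $\nu$, the same relations hold with both brackets replaced by their adjoints.

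The second part of the next lemma was conjectured in [4, 7].

**Lemma 3.1.** *For real $\nu$, the matrix $\check R(\nu)$ is unitary. For $j=\ell$, and with $\Sigma=(-1)^m\otimes1$,*
$$\check R'(0)=-\frac{i}{p\sin\gamma}\,\Sigma h\Sigma.$$

*Proof.* The two brackets on the right of (3.2) and their adjoints act irreducibly if $\mu\neq0$, and also if $j=\ell$ and $\mu=0$. Indeed, the family is self-adjoint, and every invariant subspace contains a vector annihilated by both lowering operators. For a vector $\sum_kb_k|k,n-k\rangle$ with $n\geqslant1$, the lowering operators impose two-term recursions on $b_k$. If $n>\min(j,\ell)$, one equation has a single term, and all $b_k$ vanish. Otherwise the two recursions are incompatible. For $\mu\neq0$ their ratios have different moduli, and for $j=\ell$, $\mu=0$ they differ by $e^{2i\gamma(n+1)}\neq1$. Only $|0,0\rangle$ remains, which proves irreducibility. By Schur's lemma $\check R^\dagger\check R$ is a scalar, and (3.1) shows that it equals one.

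Now let $j=\ell$, $K=i\mathsf k=e^{i\gamma(m+1)}$ and $\Delta_\pm=S^+\otimes K^{\pm1}+K^{\mp1}\otimes S^+$. At first order, (3.2) says that the Hermitian operator $h'=ip\sin\gamma\,\Sigma\check R'(0)\Sigma$ satisfies
$$[h',\Delta_\pm]=\pm i\sin\gamma\,(S^+\otimes K^{\pm1}-K^{\mp1}\otimes S^+).\tag{3.3}$$
We check that $h$ does too. In the basis $\xi^a=\sqrt{\{a\}}\,|a-1\rangle$, the map $\mathfrak q^\dagger$ is the product of $\mathbb C[\xi]/(\xi^p)$. Moreover $S^\pm\xi^a=\{a\}\xi^{a\pm1}$, with $\xi^0$ read as zero. The identity $\{a\}e^{i\gamma b}+e^{-i\gamma a}\{b\}=\{a+b\}$ gives
$$\mathfrak q^\dagger\Delta_+=S^+\mathfrak q^\dagger,\qquad\mathfrak qS^+=\Delta_+\mathfrak q+|0\rangle\otimes K+K^{-1}\otimes|0\rangle.$$
The second relation is the adjoint of the computation for $S^-$, and its extra terms come from the missing $\xi^0$. Writing $\xi$ also for multiplication by $\xi$, we obtain
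$$\begin{aligned}[\mathfrak q\mathfrak q^\dagger,\Delta_+]&=|0\rangle\otimes K\mathfrak q^\dagger+K^{-1}\mathfrak q^\dagger\otimes|0\rangle,\\ [(1\otimes\mathfrak q^\dagger)(\mathfrak q\otimes1),\Delta_+]&=|0\rangle\otimes K\mathfrak q^\dagger+K^{-1}\otimes\xi K,\\ [(\mathfrak q^\dagger\otimes1)(1\otimes\mathfrak q),\Delta_+]&=\xi K^{-1}\otimes K+K^{-1}\mathfrak q^\dagger\otimes|0\rangle,\\ [\mathfrak q^\dagger\mathfrak q,S^+]&=\xi(K+K^{-1}).\end{aligned}$$
Since $\xi(K-K^{-1})=2i\sin\gamma\,S^+$, the combination (2.1) satisfies (3.3) with the upper sign. Complex conjugation gives the lower sign. By irreducibility $h-h'$ is a scalar. It vanishes because both operators equal $2\cos\gamma$ on $|0,0\rangle$. ∎

### 3.2 Functional relations

For $\alpha\in\mathbb C$, the twisted Hamiltonian $\mathsf H(\alpha)$ is obtained from $\mathsf H$ by multiplying each term that moves a hole by $n$ sites with $e^{2\pi i\alpha n/N}$. Let $\mathsf S$ translate all holes by one site, and fix a square root of $\mathsf S$ by functional calculus.

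The transfer matrix $t_j(u;\alpha)$ moves each hole from $x_i$ to $x_i+s_i$, where $s_i\in\{-\frac j2,\dots,\frac j2\}$ is the spin in $W_j$. Its weight is
$$\prod_{i=1}^Le^{i(\pi+2\pi\alpha/N)s_i}\,\langle s_i,m_i'|R_j(u)|s_{i+1},m_i\rangle,\qquad s_{L+1}=s_1,\tag{3.4}$$
where $m_i'$ are the new cluster sizes. For odd $j$, this means that we move the holes by $s_i+j/2$ and then apply $\mathsf S^{-j/2}$. On each eigenspace of $\mathsf S$, the operator $t_j$ is an ordinary twisted transfer matrix of the spin chain.

We shall multiply (3.4) by *insertions* $D_i(x_i,s_i)$. For $\mathrm{Im}\,u=\pi/2$ and real $\alpha$, the result is the trace over $W_j$ of a product of unitaries and of the diagonal operators $D_i$. Hence
$$\text{its norm is at most }(j+1)\textstyle\prod_i\sup|D_i|.\tag{3.5}$$
We write $f^\pm(u)=f(u\pm i\pi/2)$ and $t_0=1$, and call $|\mathrm{Im}\,u|\leqslant\pi/2$ *the strip*.

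**Proposition 3.2.** *For fixed $\alpha$, the operators $t_j(u;\alpha)$ commute, and $t_j(u;\alpha)^\dagger=t_j(\bar u;\bar\alpha)$. They satisfy*
$$t_j^+t_j^-=1+t_{j-1}t_{j+1}\quad(1\leqslant j\leqslant\ell),\qquad t_{\ell+1}^+t_{\ell+1}^-=1+\Theta\,t_\ell+t_\ell^2,\tag{3.6}$$
*where $\Theta$ is independent of $u$. With $b=\pi|\mathrm{Im}\,\alpha|L/N$, we have in the strip*
$$\|\Theta\|\leqslant2e^{pb},\qquad\|t_j\|\leqslant(j+1)e^{jb},\qquad\|t_{\ell+1}\|\leqslant p\,e^{(\ell+1)b}\,|\tanh(u/2)|^L.\tag{3.7}$$
*Finally,*
$$t_\ell(\tfrac{i\pi}2)=(-1)^{N-1}e^{-i\pi p\alpha\mathsf C/N}\mathsf S^{-p/2},\qquad t_\ell'(\tfrac{i\pi}2)=-\frac{i\pi p}N\,\mathsf H(\alpha)\,t_\ell(\tfrac{i\pi}2).\tag{3.8}$$

*Proof.* Commutativity and the first relation in (3.6) are the usual consequences of fusion [18]. The fusion recursion defines $t_{\ell+2}$ and extends this relation to $j=\ell+1$. The entrywise adjoint of $\mathcal L(\lambda)$ is $\sigma^y\mathcal L(\bar\lambda)\sigma^y$. This gives the formula for $t_1^\dagger$, and the recursion gives it for all $j$.

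The bound on $t_j$ follows from (3.5) on the upper boundary of the strip, by taking adjoints on the lower boundary, and from the maximum principle inside. Since $R_{\ell+1}(0)=0$, the operator $t_{\ell+1}$ has a zero of order $L$ at $u=0$. We may thus apply the maximum principle to $t_{\ell+1}/\tanh^L(u/2)$, whose denominator has modulus one on the boundary.

The closure relation is well known [20], and we recall its proof. The operator $\Theta=t_{\ell+2}-t_\ell$ is the trace of a product of $p$ matrices $\left(\begin{smallmatrix}t_1&-1\\1&0\end{smallmatrix}\right)$ with arguments spaced by $i\pi$. As $t_1$ has period $ip\pi$, this trace has period $i\pi$. At a possible pole, exactly one factor $t_1$ is singular, to order at most $L$, and it multiplies $t_{\ell+1}$ at its zero. So $\Theta$ is entire and bounded, hence constant. At $u=+\infty$ we have $t_1=z+z^{-1}$, where $z$ is a unitary times $e^{i\pi\alpha L/N}$. Thus $\Theta=z^p+z^{-p}$.

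At $u=i\pi/2$, the weight (3.4) forces $x_i+s_i=x_{i+1}-p/2$, and then $\sum_is_i=-p\mathsf C/2$. This gives the first formula in (3.8). The second follows from Lemma 3.1, because the factors $e^{i\pi s_i}$ remove the conjugation by $\Sigma$. ∎

### 3.3 Low-energy eigenvalues

Define the momentum $\mathsf P$ by $\mathsf S^p=e^{2\pi ip\mathsf P/N}$, with $-\frac N{2p}<\mathsf P\leqslant\frac N{2p}$, and set
$$\mathsf P_\pm(\alpha)=\tfrac12\big(\mathsf H(\alpha)\pm(\mathsf P+\alpha\mathsf C)\big).$$

**Proposition 3.3.** *Let $\alpha$ be real. Consider a joint eigenvector of the transfer matrices and $\mathsf S$, with $\mathsf H(\alpha),|\mathsf C|,|\alpha|\leqslant\Lambda$. For large $N$, we have $\mathsf P_\pm(\alpha)\geqslant-C_0$, where $C_0$ depends only on $\ell$. Moreover,*
$$t_\ell(u)=\pm\exp\Big(-\frac{\pi p}N\big(\mathsf P_+(\alpha)e^u+\mathsf P_-(\alpha)e^{-u}\big)+O\big(e^{3|\mathrm{Re}\,u|}/N^3\big)\Big)\tag{3.9}$$
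*for $u$ in the strip with $e^{|\mathrm{Re}\,u|}\leqslant\epsilon_0N$. The constant $\epsilon_0>0$ and the error term depend only on $\ell$ and $\Lambda$.*

*Proof.* Let $t$ and $Y$ be the eigenvalues of $t_\ell$ and $t_{\ell-1}t_{\ell+1}$. For real $u$, the value $t(u)$ is real and $|t^\pm(u)|^2=1+Y(u)$. By (3.7), there is $a>0$ with
$$|Y(u)|\leqslant C\,|\tanh(u/2)|^L\leqslant C\exp(-aNe^{-|\mathrm{Re}\,u|})\quad\text{for }|\mathrm{Im}\,u|\leqslant\pi/4.\tag{3.10}$$
Since $t$ is a rational function of $e^{u/p}$, the Poisson–Jensen formula reads
$$t(u)=\pm\prod_k\tanh\frac{u-u_k}2\;\exp\int_{\mathbb R}\frac{\log(1+Y(u'))}{2\pi\cosh(u-u')}\,du',\tag{3.11}$$
where $u_k$ are the zeros inside the strip. By (3.8), the logarithmic derivative at $i\pi/2$ gives
$$\frac{\pi p}N\mathsf H(\alpha)=\sum_k\mathrm{Re}\frac1{\cosh u_k}-\int_{\mathbb R}\frac{\cosh u}{2\pi\sinh^2u}\log(1+Y(u))\,du.$$
The positive part of $\log(1+Y)$ contributes $O(1/N)$ by (3.10). All other contributions are non-negative. Therefore
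$$\sum_ke^{-|\mathrm{Re}\,u_k|}\cos(\mathrm{Im}\,u_k)+\int_{\mathbb R}e^{-|u|}\,|\log(1+Y(u))|\,du\leqslant\frac CN.\tag{3.12}$$

For small $\epsilon_1>0$, there is no zero with $e^{|\mathrm{Re}\,u_k|}\leqslant\epsilon_1N$. If $|\mathrm{Im}\,u_k|\leqslant\pi/4$, this follows from (3.12). Otherwise (3.6) would give $Y(u_k\mp i\pi/2)=-1$, contrary to (3.10).

Take $\epsilon_0\ll\epsilon_1$, $e^{|\mathrm{Re}\,u|}\leqslant\epsilon_0N$ and $|\mathrm{Im}\,u|\leqslant5\pi/8$. In (3.11), the part $|u'|\leqslant|\mathrm{Re}\,u|+1$ of the integral is $O(e^{3|\mathrm{Re}\,u|}/N^3)$. This follows from (3.10), after pushing the contour away from the pole of the kernel. We expand the rest of the integral and the logarithm of the product in powers of $e^{\pm u}$. Only odd powers $n$ occur, and for these $|\cos n\theta|\leqslant n\cos\theta$ when $|\theta|\leqslant\pi/2$. By (3.10) and (3.12), the powers $n\geqslant3$ are absorbed in the same error. The first powers give $-a_+e^u-a_-e^{-u}$, where
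$$a_\pm=2\sum_{\pm\mathrm{Re}\,u_k>0}e^{\mp u_k}-\frac1\pi\int_0^\infty e^{-u}\log(1+Y(\pm u))\,du.$$
These numbers are real and $O(1/N)$. By (3.10), they are bounded below by $-C/N$ with $C$ depending only on $\ell$. Comparing the value and the derivative at $i\pi/2$ with (3.8), we find $a_\pm=\frac{\pi p}N\mathsf P_\pm(\alpha)+O(N^{-3})$. ∎

## 4 The superconformal algebra

In this section, we show that the density obeys a wave equation, and we deduce the relations (2.3) from it.

### 4.1 The wave equation

The Hamiltonian is a sum of $O(N)$ bounded terms of finite range. Expanding the twist therefore gives
$$\mathsf H(\alpha)=\mathsf H+\alpha\mathcal J+\alpha^2\mathcal M+O(1/N),\qquad\|\mathcal M\|\leqslant C,\tag{4.1}$$
and $\|\mathsf H(\alpha)-\mathsf H-\alpha\mathcal J\|\leqslant C\alpha^2$ for all real $\alpha$. For an integer $n$, conjugation by $\exp(\frac{2\pi in}N\sum_{x\in X}x)$ shows that $\mathsf H(n)=\{\mathsf Q_n,\mathsf Q_n^\dagger\}\geqslant0$. Hence
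$$\pm\mathcal J\leqslant\mathsf H/n+Cn\qquad\text{for all integers }n\geqslant1.\tag{4.2}$$
In particular, $\mathsf Q_m\Pi_\Lambda$ and $\mathsf Q_m^\dagger\Pi_\Lambda$ are bounded uniformly in $N$.

**Lemma 4.1.** *For $\Lambda'\geqslant16\Lambda$, we have $\|(1-\Pi_{\Lambda'})\rho_m\Pi_\Lambda\|\leqslant C/\sqrt{\Lambda'}$, with $C$ independent of $\Lambda'$.*

*Proof.* As $\rho_m$ preserves the charge, we may drop the charge cut-off from the projectors. Let $B$ be the resulting operator. By (2.2), both $[\mathsf Q_0,B]$ and $[\mathsf Q_0^\dagger,B]$ are bounded. Thus
$$\|\mathsf H^{1/2}B\|\leqslant\|\mathsf Q_0B\|+\|\mathsf Q_0^\dagger B\|\leqslant2\sqrt\Lambda\,\|B\|+C.$$
We conclude with $\sqrt{\Lambda'}\,\|B\|\leqslant\|\mathsf H^{1/2}B\|$. ∎

**Proposition 4.2.** *For $m\neq0$, the operator $B=\Pi_\Lambda\rho_m\Pi_\Lambda$ is bounded uniformly in $N$, and*
$$\lim_{N\to\infty}\big\|[\mathsf H,[\mathsf H,B]]-m^2B\big\|=0.$$

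*Proof.* Set $\alpha=0$. For small $\epsilon>0$, let $\nu=\log(\epsilon N/\pi p)$ and $U_\pm=t_\ell(\pm\nu+\frac{i\pi}2)\,t_\ell(\frac{i\pi}2)^{-1}$. On the range of $\Pi_\Lambda$, Proposition 3.3 shows that $\mathsf P$ is bounded and that
$$U_\pm=1\mp i\epsilon\,\mathsf P_\pm+O(\epsilon^2+1/N).\tag{4.3}$$
Since $\mathsf S\rho_m\mathsf S^{-1}=e^{-2\pi im/N}\rho_m$, we also have $[\mathsf P,B]=-mB$.

By (3.8), $U_\pm$ is, up to a phase, the operator (3.4) with the displacements $n_i=s_i+p/2$. Let $f(x)=e^{2\pi imx/N}$. The commutator with $\rho_m$ multiplies the weight by $\sum_i(f(x_i+n_i)-f(x_i))$. Each of these $L$ insertions is $O(1/N)$, so (3.5) gives $\|[\rho_m,U_\pm]\|\leqslant C$. Now $U_+U_-=1-i\epsilon\mathsf P+O(\epsilon^2+1/N)$ on the range of $\Pi_\Lambda$, and hence
$$\epsilon|m|\,\|B\|\leqslant C+C(\epsilon^2+1/N)\|B\|.$$
For a fixed small $\epsilon$, this bounds $\|B\|$.

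Next, consider $[[\rho_m,U_+],U_-]=[\rho_m,U_+]U_--U_-[\rho_m,U_+]$. Both terms consist of two rows, in opposite orders, with an insertion on the row of $U_+$. The $L$ insertions are conjugate under relabelling, so it suffices to treat $i=1$. Up to a phase and an error $O(N^{-2})$, this term is
$$\frac{2\pi im}N\;\mathrm{tr}_{+-}\Big(\mathsf s^{\,n_++n_-}\;n_+\,(\mathcal T_+\mathcal T_--\mathcal T_-\mathcal T_+)\Big)f(x_1).$$
Here $\mathcal T_\pm$ are the unitary monodromy matrices, $n_\pm$ are the displacements regarded as operators on the two auxiliary spaces, and $\mathsf s$ shifts the coordinate $x_1$.

By the Yang–Baxter equation, $\mathcal T_-\mathcal T_+=R\,\mathcal T_+\mathcal T_-R^{-1}$ with the unitary matrix $R=R_\ell(2\nu+i\pi/2)$. This matrix commutes with $n_++n_-$, and $\|[R,n_+]\|\leqslant Ce^{-2\nu/p}$. Cyclicity of the auxiliary trace and summation over $i$ give
$$\|[[\rho_m,U_+],U_-]\|\leqslant C\big(N^{-1}+(\epsilon N)^{-2/p}\big).$$
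We compress with $\Pi_\Lambda$ and insert (4.3). This gives $\limsup_N\|[[B,\mathsf P_+],\mathsf P_-]\|\leqslant C\epsilon$ for every small $\epsilon$. Finally, $4[[B,\mathsf P_+],\mathsf P_-]=[\mathsf H,[\mathsf H,B]]-m^2B$. ∎

### 4.2 Commutation relations

The limits $\hat{\mathsf H}$, $\hat{\mathsf C}$, $\hat{\mathsf P}$ and $\hat{\mathsf Q}_0$ exist because these operators are bounded on each low-energy subspace and commute with $\mathsf H$. By Lemma 4.1 and Proposition 4.2, the sequence $\rho_m\phi_N$ represents a vector of $\mathcal H$ for each $\phi\in\mathcal D$. The wave equation splits the resulting operator as
$$\hat\rho_m=J_m+\bar J_{-m},\qquad[\hat{\mathsf H},J_m]=-mJ_m,\qquad[\hat{\mathsf H},\bar J_m]=-m\bar J_m\qquad(m\neq0).$$
Both parts shift the energy by a fixed amount. They therefore preserve $\mathcal D$, and they are bounded on subspaces of bounded energy and charge. Moreover $J_m^\dagger=J_{-m}$ and $\bar J_m^\dagger=\bar J_{-m}$.

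The sequences $\mathsf Q_m\phi_N$ and $\mathsf Q_m^\dagger\phi_N$ are bounded. They need not lie in $\mathcal H$, but in each relation (2.2) they are paired with a sequence that does. These relations thus pass to the limit. In particular, $\hat{\mathsf Q}_m=[\hat\rho_m,\hat{\mathsf Q}_0]$ preserves $\mathcal D$.

**Proposition 4.3.** *Theorem 2.1(i) holds, except possibly for the identity $\hat{\mathsf C}=J_0+\bar J_0$.*

*Proof.* We abbreviate $\hat Q=\hat{\mathsf Q}_0$. For $m\neq0$, let $G_m^+=[J_m,\hat Q]$ and $\bar G^+_m=[\bar J_m,\hat Q]$. We define $G^-_m$ and $\bar G_m^-$ by taking adjoints. Every relation below has a barred counterpart. Indices of $J$ are non-zero until Step 3.

*Step 1: the action of the currents.* We separate $[\hat\rho_m,\hat\rho_n]=0$ and $[\hat\rho_n,\hat{\mathsf Q}_m]=\hat{\mathsf Q}_{m+n}$ according to the energy shifts $\pm m\pm n$. For non-zero $m$, $n$ and $m+n$, this gives
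$$[J_m,J_n]=[J_m,\bar J_n]=[J_n,\bar G^+_m]=0,\qquad[J_n,G^+_m]=G^+_{m+n}.$$
It also gives
$$\kappa_m:=[J_m,J_{-m}]=[\bar J_m,\bar J_{-m}],\qquad\hat Q=[J_{-m},G_m^+]+[\bar J_m,\bar G^+_{-m}].$$
Writing $\bar G^+_{-n}=[\bar J_a,\bar G^+_{-n-a}]$ with $a\neq0,-n$, we find $[J_n,\bar G^+_{-n}]=0$ as well.

The Jacobi identity gives $[J_{-a-b},G^+_{a+b}]=[J_a,G^+_{-a}]$ for non-zero $a$, $b$ and $a+b$. Hence $G_0^+=[J_{-m},G_m^+]$ is independent of $m$. Choosing $m\neq\pm n$, we compute its commutators with $J_n$ and $\bar J_n$. Altogether,
$$\hat Q=G_0^++\bar G_0^+,\qquad[J_n,G_m^\pm]=\pm G^\pm_{m+n},\qquad[J_n,\bar G_m^\pm]=0\qquad(m\in\mathbb Z).\tag{4.4}$$

*Step 2: vanishing anticommutators.* By (4.4), the currents shift the two indices of a mixed anticommutator independently. If it vanishes for one pair of indices, it vanishes for all.

Commuting $\hat Q^2=0$ with $J_m$ and then $\bar J_n$ gives $\{G^+_m,\bar G^+_n\}=0$. Thus $\{G_m^+,G_0^+\}=0$ for $m\neq0$. A further commutator gives $\{G^+_m,G^+_n\}=-\{G^+_{m+n},G^+_0\}$ for $m,n\neq0$. Commuting $\{G_1^+,G_1^+\}=0$ with $J_{-2}$ settles the case $m+n=0$. So $\{G_m^+,G_n^+\}=0$ for all $m,n$.

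From $\hat{\mathsf H}=\{\hat Q,\hat Q^\dagger\}$ we obtain
$$aJ_a=\{G_a^+,\hat Q^\dagger\}-\{\hat Q,G_a^-\}.\tag{4.5}$$
For $a+b\neq0$, the commutator with $\bar J_b$ gives $\{G_a^+,\bar G_b^-\}+\{\bar G_b^+,G_a^-\}=0$. Commuting with $J_n$ gives the same relation at the index $a+n$, with a relative minus sign. Both terms therefore vanish, for all indices. By (4.5), $[J_a,\bar J_b]=0$ without exception. The two families of operators thus supercommute. As $\kappa_m$ belongs to both families, it is central.

*Step 3: the remaining anticommutator.* Let $A_{a,b}=\{G_a^+,G_b^-\}$, so that $[J_n,A_{a,b}]=A_{a+n,b}-A_{a,b+n}$. Equation (4.5) reads $A_{a,0}-A_{0,a}=aJ_a$. Its commutator with $J_b$ is
$$A_{a,b}+A_{b,a}=A_{a+b,0}+A_{0,a+b}+a\kappa_a\delta_{a+b,0}.\tag{4.6}$$
Fix $s$ and let $O(x)=A_{x,s-x}-A_{s-x,x}$. For $a+b\neq0,s$, commuting (4.6) with $J_{s-a-b}$ gives
$$O(a)+O(b)=O(a+b)+O(0).$$
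For $a+b=s$ this relation is trivial. So $O$ is affine, and $O(s-x)=-O(x)$. It follows that
$$A_{a,b}-A_{b,a}=(a-b)J_{a+b},\tag{4.7}$$
where the case $a+b=0$ defines $J_0$.

Commuting (4.7) with $J_{-a-b}$ and using (4.6), we find $b\kappa_b-a\kappa_a=(b-a)\kappa_{a+b}$. The choice $(a,b)=(-1,2)$ gives $\kappa_2=2\kappa_1$. Induction with $a=1$ then gives $\kappa_m=m\kappa$, where $\kappa=\kappa_1$. We set
$$c=3\kappa,\qquad L_s=\tfrac12(A_{s,0}+A_{0,s})+\tfrac\kappa8\delta_{s,0}.$$
Then (4.6) and (4.7) are the last relation of (2.3).

*Step 4: the other relations.* Commuting that relation with $J_n$ gives $[J_n,J_0]=0$ and $[J_n,L_m]=nJ_{m+n}$. Since $(G_a^+)^2=0$, we have $[A_{a,m-a},G_a^+]=0$, which means
$$[L_m,G_a^+]=(\tfrac m2-a)[J_m,G_a^+].$$
For $m=0$, comparison with $[\hat{\mathsf H},G_a^+]=-aG^+_a$ gives $[J_0,G_a^+]=G_a^+$ when $a\neq0$. By (4.4), this holds for $a=0$ too. The Virasoro relation follows by commuting $L_m$ with $A_{0,n}$.

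Finally, $\mathsf Q_0$ commutes with $\mathsf H$. The limit of $\mathsf T_m$ is therefore the same expression in the limits $\hat{\mathsf Q}_m$, which equals $L_m+\bar L_{-m}-\frac c{12}\delta_{m,0}$. ∎

## 5 The central charge

We now compute $\kappa=c/3$. We first show that a twist acts as the spectral flow of [21]. We then continue to an imaginary twist, where $\kappa$ is bounded by the functional relations.

### 5.1 Spectral flow

Call a bounded sequence $\phi_N$ of bounded charge *tame* if $\langle\phi_N|\mathsf H|\phi_N\rangle$ is bounded. Tame sequences represent a dense subspace of $\mathcal H$. For real $\alpha$, (4.1) and (4.2) show that this notion does not change if $\mathsf H$ is replaced by $\mathsf H(\alpha)$. The construction of Section 2, applied to $\mathsf H(\alpha)$, thus gives the same space $\mathcal H$ and a self-adjoint operator $\hat{\mathsf H}(\alpha)$ on it.

**Proposition 5.1.** *For real $\alpha$, we have on $\mathcal D$*
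$$\hat{\mathsf H}(\alpha)=\hat{\mathsf H}+\alpha(J_0-\bar J_0)+\kappa\alpha^2.\tag{5.1}$$

*Proof.* First let $\alpha=n$ be an integer. Take $\psi\in\mathcal D$ and a sequence $\phi_N$ with bounded spectral support for $\mathsf H(n)$. Then $\mathsf Q_n\phi_N$ and $\mathsf Q_n^\dagger\phi_N$ are tame, and therefore
$$\langle\hat{\mathsf H}(n)\phi|\psi\rangle=\langle\phi|\{\hat{\mathsf Q}_n,\hat{\mathsf Q}_n^\dagger\}\psi\rangle.$$
Such $\phi$ form a core, so (5.1) follows from (2.3). It remains to show that $\hat{\mathsf H}(\alpha)\psi$ is a quadratic polynomial in $\alpha$.

Call a sequence $\xi_N$ *regular* if, on tame sequences, $\lim\langle\phi_N|\xi_N\rangle$ is a bounded functional of $\phi\in\mathcal H$. Represent $\psi$ by a sequence $\chi_N$ with bounded energy. Since $\psi$ is in the domain of $\hat{\mathsf H}(1)$, it also has a representative $\chi_N+\delta_N$ for which $\mathsf H(1)(\chi_N+\delta_N)$ is bounded. The sequence $\delta_N$ is tame and null.

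Polarising (4.2) and letting first $N$ and then $n$ tend to infinity, we obtain $|\lim\langle\phi_N|\mathcal J\delta_N\rangle|\leqslant C\|\phi\|$. So $\mathcal J\delta_N$ is regular. By (4.1), up to a null sequence,
$$\mathsf H(\alpha)(\chi_N+\alpha\delta_N)=\mathsf H\chi_N+\alpha(\mathcal J\chi_N+\mathsf H\delta_N)+\alpha^2(\mathcal M\chi_N+\mathcal J\delta_N).$$
The first and third coefficients are regular. The case $\alpha=1$ shows that the second one is too. Hence $\psi$ is in the domain of $\hat{\mathsf H}(\alpha)$, and $\hat{\mathsf H}(\alpha)\psi$ is quadratic. ∎

For complex $\alpha$, we define $\hat{\mathsf H}(\alpha)$ and $\hat{\mathsf P}_\pm(\alpha)$ by the polynomial (5.1).

### 5.2 The upper bound

For $w$ in the strip, let $\hat t_j(w;\alpha)$ be the limit of $t_j(w+\log(N/\pi p);\alpha)$, acting on bounded sequences of a fixed charge. By (3.7), it is bounded, entire in $\alpha$, and holomorphic in the interior of the strip. It satisfies (3.6). At complex $\alpha$ these operators are not normal, and we need to control their boundary values.

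We shall use the two-constants theorem in the following form. If an entire operator-valued function of $\alpha$ is $O(1)$ on a disc centred at $0$ and $O(\varepsilon)$ on its real diameter, then it is $O(\varepsilon^\omega)$ at an interior point. For a fixed point, $\omega$ tends to $1$ as the radius grows.

**Lemma 5.2.** *Let $\alpha\in\mathbb C$ and let $w_0$ be an interior point of the strip. For every compact subset of the closed strip, there is an integer $n$ such that $\hat t_j(w_0;\alpha)^n\,\hat t_j(w;\alpha)$ is norm-continuous in $w$ on this subset.*

*Proof.* First let $\alpha$ be real, and let $t(w)$ be an eigenvalue of the shifted lattice operator. By (3.7), the function $\Phi=\log(C/|t|)$ is non-negative and superharmonic in the strip. The Riesz representation gives $\int_D\Phi\leqslant C_D\Phi(w_0)$ for the area integral over any bounded part $D$ of the strip.

Just outside the strip, (3.6) gives $\log|t(w)|\leqslant C+\Phi(w\mp i\pi)$. The sub-mean-value inequality for $\log|t|$ now yields $\log|t(w)|\leqslant C+n\Phi(w_0)$ on a neighbourhood of the compact subset. Hence $t(w_0)^nt(w)$ is bounded on this neighbourhood, and Lipschitz on the subset.

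These estimates are uniform in $N$, in real $\alpha$ and in the eigenvector. They hold in operator norm because the operators are normal and commute. For complex $\alpha$, we apply the two-constants theorem to the increments in $w$ and obtain Hölder continuity. ∎

**Proposition 5.3.** *We have $\kappa\leqslant\ell/p$ on $\mathcal H$.*

*Proof.* We divide the proof into four steps.

*Step 1: an invariant subspace.* For real $\alpha$, the operator $\hat t_j(w;\alpha)$ preserves $\mathcal H$ and commutes with (5.1). Consider the joint spectrum of $(\hat{\mathsf H},J_0-\bar J_0,\kappa)$. Small neighbourhoods of two distinct points have disjoint images under (5.1) for all $\alpha$ in some interval. The corresponding block of $\hat t_j$ vanishes on this interval, and hence for all $\alpha\in\mathbb C$. Thus $\hat t_j(w;\alpha)$ commutes with these three operators, and also with $\hat{\mathsf P}$. We restrict all operators to a spectral subspace of fixed charge and bounded $\hat{\mathsf H}$.

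Let $\hat s$ be the limit of $t_\ell(i\pi/2)$. It is unitary and independent of $\alpha$. For real $\alpha$, (3.9) gives
$$\hat s^{-1}\hat t_\ell(w;\alpha)=\exp(-\hat{\mathsf P}_+(\alpha)e^w)+O(e^{3w}),\qquad w\to-\infty.\tag{5.2}$$
By the two-constants theorem, the same holds for each complex $\alpha$ with an error $O(e^{2w})$.

*Step 2: scalar inequalities.* Let $\alpha=i\eta$ with $\eta>0$ large. The restricted operators generate a commutative Banach algebra. Choose a character that maps $\kappa$ to its norm $\kappa_*$, and let $\tau_j(w)$ be the image of $\hat t_j(w;i\eta)$. From (5.1) and (5.2),
$$\lim_{w\to-\infty}e^{-w}\log|\tau_\ell(w)|=\tfrac12\kappa_*\eta^2+O(1).\tag{5.3}$$
From now on, constants do not depend on $\eta$.

Let $g(w)=-4\pi e^{-w}$ and $\sigma(w)=1/(2\pi\cosh w)$, so that $\int\sigma=1/2$. Since $L/N\to2/p$, the bounds (3.7) become, for real $w$,
$$\log|\tau_j|\leqslant\frac{2\pi j\eta}p+C,\qquad\log|\tau_{\ell+1}|\leqslant g+2\pi\eta+C.\tag{5.4}$$
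Moreover, $\tau_{\ell+1}e^{-g}$ is bounded in the strip, and the image of $\Theta$ has modulus at most $2e^{2\pi\eta}$.

By Lemma 5.2, each $\tau_j$ either vanishes identically in the interior of the strip or is continuous on its closure. In both cases, subharmonicity and (3.6) give on the real line
$$\begin{aligned}\log|\tau_j|&\leqslant\sigma*\log(1+|\tau_{j-1}\tau_{j+1}|)\qquad(1\leqslant j\leqslant\ell),\\ \log|\tau_{\ell+1}|&\leqslant g+\sigma*\log\big(1+2e^{2\pi\eta}|\tau_\ell|+|\tau_\ell|^2\big).\end{aligned}\tag{5.5}$$

*Step 3: reduction to one inequality.* Write $y_j=\max(0,\log|\tau_j|)$ and $\varepsilon=\log|\tau_{\ell-1}\tau_{\ell+1}|$, and let $\varepsilon_+$ be the positive part of $\varepsilon$. For $j<\ell$, we have $y_j\leqslant\sigma*(y_{j-1}+y_{j+1})+C$, with $y_0=0$. Iteration gives
$$y_{\ell-1}\leqslant\mathcal G*y_\ell+C$$
with an even kernel $\mathcal G\geqslant0$. Its mass is $(\ell-1)/\ell$, because the constant solutions of the corresponding homogeneous equations are linear in $j$.

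By (5.4), $y_\ell\leqslant2\pi\eta+C$. Hence (5.5) gives
$$\log|\tau_{\ell+1}|\leqslant g+\pi\eta+\sigma*y_\ell+C,\qquad y_\ell\leqslant\sigma*\varepsilon_++C.$$
Combining these inequalities, we obtain
$$\varepsilon\leqslant g+\beta+\mathcal K*\varepsilon_+,\qquad\beta=\pi\eta+C,\qquad\mathcal K=(\sigma+\mathcal G)*\sigma.$$
The kernel $\mathcal K$ is even and non-negative. Its mass is $1-\delta$, where $\delta=p/(4\ell)$.

*Step 4: the energy estimate.* The map $\varphi\mapsto(g+\beta+\mathcal K*\varphi)_+$ is a monotone contraction on bounded functions. Its fixed point $\varphi$ therefore dominates $\varepsilon_+$. This fixed point is increasing and Lipschitz, vanishes near $-\infty$, and tends to $\beta/\delta$ at $+\infty$.

Where $\varphi>0$, we have $g'=\varphi'-\mathcal K*\varphi'$. For every $x$, the integral of $\varphi(w)(\varphi'(w-x)+\varphi'(w+x))$ equals $\varphi(\infty)^2$. Therefore
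$$\int\varepsilon_+\,g'\leqslant\int\varphi\,g'=\frac\delta2\,\varphi(\infty)^2=\frac{\beta^2}{2\delta}.$$
By (5.4), $\varepsilon\leqslant g+C\eta$, so that $\int\min(1,e^\varepsilon)\,g'=O(\eta)$. We also have $\sigma(w-w')\leqslant e^wg'(w')/4\pi^2$. Thus (5.5), with $j=\ell$, gives
$$e^{-w}\log|\tau_\ell(w)|\leqslant\frac1{4\pi^2}\int\log(1+e^\varepsilon)\,g'\leqslant\frac{\eta^2}{8\delta}+O(\eta).$$
We compare with (5.3) and let $\eta\to\infty$. This gives $\kappa_*\leqslant1/(4\delta)=\ell/p$. ∎

### 5.3 Proof of the main result

*Proof of Theorem 2.1.* Consider the vectors of $\mathcal D$ annihilated by all positive modes and by $G_0^-$ and $\bar G_0^-$. Since $\hat{\mathsf H}\geqslant0$, every non-zero submodule of $\mathcal D$ contains such a vector. By unitarity, these vectors generate a dense subspace of $\mathcal H$.

The operators $c,L_0,\bar L_0,J_0,\bar J_0$ commute and preserve the space of these vectors. The squared norms of descendants are expectation values of polynomials in them. Each point of their joint spectrum on this space is therefore a pair of unitary highest weights. By Proposition 5.3, $c\leqslant c_\ell<3$. The classification leaves only finitely many points, so $\mathcal H$ is an orthogonal sum of products of modules of level $k\leqslant\ell$.

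Next we identify the charge. The operators
$$Z=\hat{\mathsf P}-L_0+\bar L_0,\qquad\zeta=\hat{\mathsf C}-J_0-\bar J_0$$
commute with the currents and with $\hat Q$, $\hat Q^\dagger$, and hence with all generators. Write $L_0^\alpha=L_0+\alpha J_0+\frac c6\alpha^2$. By (5.1),
$$\hat{\mathsf P}_+(\alpha)=L_0^\alpha-\tfrac c{24}+\tfrac12(Z+\alpha\zeta),\qquad\hat{\mathsf P}_-(\alpha)=\bar L_0^{-\alpha}-\tfrac c{24}-\tfrac12(Z+\alpha\zeta).$$
For integer $\alpha$, the operator $L_0^\alpha$ is the image of $L_0$ under the spectral-flow automorphism. This automorphism permutes the finitely many modules of level $k$. On each of them, the minimum of $L_0^\alpha$ is thus bounded uniformly in $\alpha$.

By Proposition 3.3, $\hat{\mathsf P}_\pm(\alpha)\geqslant-C_0$. Evaluating these inequalities on minimising descendants of a highest-weight vector shows that the expectation of $Z+\alpha\zeta$ in that vector is bounded for $\alpha\in\mathbb Z$. Hence $\zeta=0$, which completes (i).

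At level $k$, the eigenvalues of $J_0+\bar J_0$ lie in $\frac1{k+2}\mathbb Z$. Those of $\hat{\mathsf C}$ lie in $\mathbb Z-2r/p$. So $p$ divides $2r(k+2)$, which completes (ii).

Finally, let $r=\pm1$. The ground state has $L=2\lfloor N/p\rfloor+1$ holes, and so $\mathsf C=\pm\ell/p$. It defines a vector $\psi\in\mathcal D$ with $\hat{\mathsf H}=0$. On this subspace $L_0=\bar L_0=c/24$, and the positivity of $\{G^+_{\pm1},G^-_{\mp1}\}$ gives $|J_0|,|\bar J_0|\leqslant c/6$. On the joint spectral support of $\psi$, we thus have
$$\frac\ell p=|J_0+\bar J_0|\leqslant\frac c3\leqslant\frac\ell p.$$
All inequalities are equalities, which proves (iii). ∎

*Proof of Corollary 2.2.* For large $\Lambda$, the limit of the correlation function along any ultrafilter is $\langle\psi|\hat A_1\cdots\hat A_n|\psi\rangle$. By (i) and (iii), this number is fixed by (2.3) and the highest weights. It does not depend on the ultrafilter, so the sequence converges.

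For the second claim, choose a residue $r$ and an ultrafilter along which the eigenvalues converge to the given point. The eigenvectors then define an eigenvector of $\hat{\mathsf H}$, and (ii) applies. ∎

## 6 Conclusion

We have shown that the exact supersymmetry of the closed $M_\ell$ chains extends, at low energy, to two commuting $\mathcal N=2$ superconformal algebras. Their currents, supercurrents and Virasoro generators are limits of sums of local lattice operators. For $N\equiv\pm1$ modulo $\ell+2$, the low-energy ground-state correlation functions of these operators are those of the $\ell$-th minimal model, for every $\ell$.

Several questions remain open. We expect that levels $k<\ell$ never occur, but our lower bound on the central charge relies on a fractional charge. It gives no information when $\ell+2$ divides $N$. We have not determined the multiplicities of the modules, and we have only considered sectors of bounded charge. The open chains of [7] require a version of Proposition 4.2 with reflecting ends.

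Finally, the construction of the algebra in Proposition 4.3 uses integrability only through Proposition 4.2. The same argument would apply to non-integrable supersymmetric couplings once the wave equation for their density is known.
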